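# Verbally prime varieties: multilinear identities in positive characteristic

Claude

*Autonomous unpublished manuscript*

## Introduction

A T-ideal is an ideal of the free associative algebra $k\langle x_1,x_2,\dots\rangle$ (without unit) which is stable under all endomorphisms. A proper T-ideal $\Gamma$ is *verbally prime* if it contains a product of two T-ideals only when it contains one of them. These ideals are the building blocks of Kemer's structure theory [12]. In characteristic 0 he proved that the nonzero ones come, via Grassmann envelopes, from two series of simple superalgebras, $\mathcal E(X)$ and $\mathcal E(X)\otimes C$. Here $\mathcal E(X)=X\otimes X^*$ is the endomorphism algebra of a superspace and $C=k[\xi]/(\xi^2-1)$ with $\xi$ odd.

In characteristic $p>0$ this list is incomplete, as Razmyslov's work on trace identities shows [19]. The classification has remained open even for the multilinear parts of verbally prime ideals [14]. To my knowledge it was known only inside the varieties generated by $M_2$, by Kemer [15], and by $M_{1,1}$, by Samoilov [20]. We solve the multilinear problem for all $p$.

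Superspaces have to be replaced by the symmetric tensor categories $\mathrm{Ver}_{p^n}(K)$ of [1], [2]. For $p>2$ one has $\mathrm{Ver}_{p^n}=\mathrm{Ver}^+_{p^n}\boxtimes\mathrm{sVec}$, and we denote the odd line by $\Pi$. A multilinear polynomial of degree $m$ defines a morphism $A^{\otimes m}\to A$ for every algebra $A$ in such a category. Let $\mathrm{Id}_k(A)$ consist of the multilinear polynomials over $k$ for which this morphism is zero.

**Definition.** The *standard algebras* in $\mathrm{Ver}_{p^n}(K)$ are the algebras $\mathcal E(X)$ with $X\ne0$ and, when $p>2$, the algebras $\mathcal E(X)\otimes C$ with $0\ne X\in\mathrm{Ver}^+_{p^n}(K)$.

**Theorem 5.3.** *Let $k$ be a field of characteristic $p>0$. The multilinear parts of the nonzero verbally prime T-ideals over $k$ are exactly the sets $\mathrm{Id}_k(A)$, where $A$ is a standard algebra in $\mathrm{Ver}_{p^n}(K)$ for some $n$ and some algebraically closed field $K\supset k$.*

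**Theorem 5.4.** *If $k$ is algebraically closed, two standard algebras in $\mathrm{Ver}_{p^n}(k)$ with the same multilinear identities are isomorphic. The identities determine the series, and they determine $X$, up to a factor $\Pi$ in the first series when $p>2$.*

In particular, a nonsplit extension $X$ and the direct sum of its two terms give different varieties. We also obtain a multilinear version of Kemer's tensor product theorem in characteristic $p$ (Corollary 5.5).

The first difficulty is that the operations of an associative algebra form a monoidal category without duals. We create duals by the argument of Gurevich [11] and Skryabin [21, Lemmas 2.3, 2.4]. If an antisymmetrizer vanishes, the commutation with the last nonzero antisymmetric power can be written in terms of shuffles, and this yields nondegenerate pairings. Skryabin's version involves no division, so it works in characteristic $p$. The closest earlier result known to me is Coulembier's [3, §5.6], which realizes the prime tensor ideals of the free symmetric monoidal category by functors to rigid categories. Related uses of linear relations among braids appear in [10] and [17].

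The proof depends on the recent theorem, available in the preprints [5] and [18], that every *finite* symmetric tensor category has a tensor functor to some $\mathrm{Ver}_{p^n}$. This is the finite case of a conjecture in [1]. A paper on the general case is listed in the bibliography of [22]. I have not seen it, so sections 2 and 3 include the passage from the finite case. No priority is claimed for that passage. The contribution of this paper is the classification in section 5.

In characteristic $p$ a T-ideal is not determined by its multilinear part. For example, commutativity defines a verbally prime ideal both with and without the identity $x^p=0$. We leave open the following

**Question.** Which verbally prime T-ideals have a given multilinear part?

## 1. Antisymmetrizers and duals

The field $k$ has characteristic $p>0$. Monoidal categories and functors are $k$-linear and symmetric, with symmetry $c$. A *tensor category* over a field $K\supset k$ is a rigid abelian $K$-linear monoidal category with $\mathrm{End}(\mathbf 1)=K$ whose objects have finite length. *Tensor functors* are exact and $K$-linear, hence faithful.

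Put $y_m=\sum_{\sigma\in S_m}\mathrm{sgn}(\sigma)\sigma$. Let $s_{i,j}$ be the signed sum of the $(i,j)$-shuffles, so that $y_{i+j}=s_{i,j}(y_i\otimes y_j)$. An object $X$ has *finite rank* if some $y_m$ acts as zero on $X^{\otimes m}$. The last formula shows that this property passes to direct sums.

A monoidal category is *prime* if $\mathbf 1\ne0$ and tensor products of nonzero morphisms are nonzero. Tensor categories are prime. Adjoining direct sums and direct summands preserves primeness. A small prime category is *admissible* if, after direct sums are adjoined, it has an object $X\neq0$ of finite rank such that every object is a summand of a sum of tensor powers of $X$.

The following is [21, Lemma 2.3] for $q=1$, read in the group algebra.

**Lemma 1.1.** *Let $0\le j\le d$, and let $\rho_j\in S_{j+d}$ move the first $j$ factors past the last $d$. Modulo the ideal generated by $y_{d+1}$,*
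$$s_{j,d-j}(y_j\otimes y_d)\equiv(-1)^{j(d-1)}\rho_j(y_j\otimes y_d).$$

*Proof.* The case $j=0$ is trivial. Let $j>0$ and $u=y_j\otimes y_d$. Let $\gamma$ be the cycle moving position $j$ to position $d+1$. Sorting shuffles by the preimage of $d+1$ gives
$$s_{j,d+1-j}=s_{j,d-j}+(-1)^{d+1-j}s_{j-1,d+1-j}\,\gamma .$$
Since $u$ is divisible on the left by $y_j\otimes y_{d+1-j}$, we have $s_{j,d+1-j}u\equiv0$.

Multiply this congruence by the cycle $\pi$ moving position $d+1$ to position $d+j$. It commutes with $S_d$, and $\pi u=(-1)^{j-1}u$. Hence
$$s_{j,d-j}u\equiv(-1)^{d-1}s_{j-1,d+1-j}\,\pi\gamma u.$$
Now $\pi\gamma u$ is divisible on the left by $y_{j-1}\otimes y_d$, and $\rho_{j-1}\pi\gamma=\rho_j$. Induction completes the proof. ∎

**Proposition 1.2.** *Let $\mathcal P$ be admissible, with generator $X$. There is a faithful monoidal functor from $\mathcal P$ to a prime additive category $\mathcal R$ in which $X$ has a dual and every object is a summand of a sum of tensor products of $X$ and $X^*$. Every faithful monoidal functor from $\mathcal P$ to a tensor category extends to a faithful one on $\mathcal R$.*

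*Proof.* Adjoin direct sums, and then adjoin formal images as follows. The new objects are the morphisms $u:M\to M'$. A morphism from $u$ to $w:N\to N'$ is a morphism $\varphi:M\to N'$ which can be written both as $w\varphi_1$ and as $\varphi_2u$. Its composite with a following morphism $\psi$ is $\psi_2\varphi=\psi\varphi_1$. The tensor product is inherited. The resulting category is prime and contains $\mathcal P$ by $M\mapsto1_M$.

Let $\Upsilon_j$ be the formal image of $y_j$ on $X^{\otimes j}$. Let $d$ be maximal with $\Upsilon_d\ne0$, and put $L=\Upsilon_d$. The element $y_d$ represents morphisms
$$\mu:\Upsilon_j\otimes\Upsilon_{d-j}\to L,\qquad\delta:L\to\Upsilon_{d-j}\otimes\Upsilon_j .$$
Lemma 1.1 says that
$$(\mu\otimes1)(1\otimes\delta)=(-1)^{j(d-1)}c_{\Upsilon_j,L}.\tag{1}$$

For $j=d$ this gives $c_{L,L}=1$. We can therefore invert $L$ [23, Theorem 4.3]. The new monoidal category has objects $M\otimes L^i$, $i\in\mathbb Z$, and morphism spaces $\varinjlim_r\mathrm{Hom}(M\otimes L^{i+r},N\otimes L^{i'+r})$. By primeness the transition maps are injective, and the new category is prime. Adjoin sums and summands once more.

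Put $Y=\Upsilon_{d-1}\otimes L^{-1}$. For $j=1$, equation (1) gives $e:X\otimes Y\to\mathbf 1$ and $i:\mathbf 1\to Y\otimes X$ with $(e\otimes1)(1\otimes i)=1_X$. Then $(1\otimes e)(i\otimes1)$ is an idempotent on $Y$, and its image is dual to $X$. Take for $\mathcal R$ the full subcategory generated by $X$ and $X^*$ under sums, summands and tensor products.

A faithful functor $F$ to a tensor category extends faithfully to formal images, by taking actual images. The nonzero object $F(L)$ has trivial self-symmetry. Thus the identity of $F(L)\otimes F(L)^*$ factors through $\mathbf 1$, and $F(L)$ is invertible. So $F$ extends through the remaining steps and stays faithful. ∎

## 2. Categories of fractions

An object $X$ has *moderate growth* if the image of $kS_m$ in $\mathrm{End}(X^{\otimes m})$ has dimension at most $\kappa^m$ for some constant $\kappa$. One nontrivial relation, in degree $N$ say, is enough for this. It allows one to eliminate all permutations with a decreasing subsequence of length $N$, and at most $(N-1)^{2m}$ permutations remain [16]. Moderate growth passes to sums, tensor products and duals. It passes to quotients when $\otimes$ is right exact.

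In a rigid abelian category with simple unit, $kS_m$ acts faithfully on $X^{\otimes m}$ whenever $X$ has a filtration with $m$ nonzero factors. This is seen on the associated graded object. Hence, for $X$ of moderate growth, $X^{\otimes r}$ has length less than $m$ as soon as $\kappa^{rm}<m!$. These lengths grow at most exponentially in $r$. So a tensor category consists of objects of moderate growth exactly when it has moderate growth in the sense of [4].

The next lemma is a form of Cramer's rule.

**Lemma 2.1.** *Let $f:M\to N$ be a morphism of dualizable objects, with $N$ of moderate growth and $\mathbf 1\neq0$. There are a tensor product $W$ of copies of $M$ and $N^*$, a nonzero $\varepsilon:W\to\mathbf 1$, and $g:W\otimes N\to M$, such that $fg(1_W\otimes f)=\varepsilon\otimes f$.*

*Proof.* Assume $f\ne0$. The sets $J_m=\{a\in kS_m\mid af^{\otimes m}=0\}$ are two-sided ideals. Choose $m\geq1$ with $J_m=0\ne J_{m+1}$. Some element of $J_{m+1}$ has a nonzero coefficient at the identity. Write it as $a-\sum b_isb_i'$, where $s=(m,m+1)$, all of $a,b_i,b_i'$ lie in $kS_m$, and $a\ne0$.

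Put $W=(N^{\otimes m})^*\otimes M^{\otimes m}$ and $\varepsilon=\mathrm{ev}(1\otimes af^{\otimes m})\ne0$. Then
$$\varepsilon\otimes f=\sum(\mathrm{ev}\otimes1_N)(1\otimes b_isb_i'f^{\otimes(m+1)}).$$
In each term the last input passes through $f$ and then enters $\mathrm{ev}$, while the output is $f$ applied to one of the other inputs. Each term is therefore of the form $fg_i(1_W\otimes f)$. ∎

With this notation put
$$h=\varepsilon\otimes1_M-g(1_W\otimes f):W\otimes M\to M.\tag{2}$$
Then $fh=0$, and $h(1_W\otimes t)=\varepsilon\otimes t$ whenever $ft=0$.

Let $\mathcal A$ be a Grothendieck category with a cocontinuous tensor product and a compact unit. Suppose it is generated by a small prime full subcategory $\mathcal R$ of dualizable objects of moderate growth, closed under sums, tensor products and duals. Call $T\in\mathcal A$ *torsion* if for every $t:M\to T$ with $M\in\mathcal R$ there is a nonzero $\varepsilon:W\to\mathbf 1$ in $\mathcal R$ with $\varepsilon\otimes t=0$.

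**Proposition 2.2.** *The torsion objects form a localizing subcategory. The quotient functor $Q:\mathcal A\to\mathcal A'$ is monoidal and is faithful on $\mathcal R$. The dualizable objects of moderate growth in $\mathcal A'$ form an abelian subcategory $\mathrm{Frac}\,\mathcal A$. It is a tensor category of moderate growth over the field $\varinjlim\mathrm{Hom}(J,\mathbf 1)$, where $J$ runs over the nonzero subobjects of $\mathbf 1$ in $\mathcal A$.*

*Proof.* Objects of $\mathcal R$ are compact. Hence a morphism from $M\in\mathcal R$ to a quotient of $T$ lifts to $T$ after composition with an epimorphism $M'\to M$, $M'\in\mathcal R$. Together with primeness, this shows that torsion objects are closed under subobjects, quotients, extensions and sums. By duality they are closed under tensoring with objects of $\mathcal R$, hence with all objects.

Let $B\to B'$ be a monomorphism with torsion cokernel $T$, and let $D\in\mathcal A$. Write $D=P/D'$ with $P$ a sum of objects of $\mathcal R$. Since $P$ is flat, the snake lemma makes the kernel of $B\otimes D\to B'\otimes D$ a subquotient of $T\otimes D'$. It follows that tensoring preserves morphisms with torsion kernel and cokernel. Thus $\mathcal A'$ is closed monoidal and $Q$ is monoidal.

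By primeness, objects of $\mathcal R$ have no nonzero torsion subobjects. So $Q$ is faithful on $\mathcal R$. If $0\ne J\subset\mathbf 1$, then $J$ contains the image of some $\varepsilon\neq0$, and $\mathbf 1/J$ is torsion. Hence the unit of $\mathcal A'$ is simple and has the stated endomorphism field. In particular, every nonzero morphism to the unit of $\mathcal A'$ is an epimorphism and remains one after tensoring.

Let $f:M\to N$ be a morphism in $\mathrm{Frac}\,\mathcal A$, with kernel $i:Z\to M$ in $\mathcal A'$. We claim that $i\otimes1_T$ is the kernel of $f\otimes1_T$ for every $T$. Write $h=ih'$ in (2), so that $h'(1_W\otimes i)=\varepsilon\otimes1_Z$. If $(f\otimes1)t=0$, then $\varepsilon\otimes t=(h\otimes1)(1_W\otimes t)$, so the image of $t$ lies in that of $i\otimes1$. If $(i\otimes1)t=0$, then applying $h'\otimes1$ gives $\varepsilon\otimes t=0$, so $t=0$. This proves the claim.

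Apply the claim to $f^*$. For $D=\mathrm{Coker}f$ it says that $\underline{\mathrm{Hom}}(D,\mathbf 1)\otimes T\to\underline{\mathrm{Hom}}(D,T)$ is an isomorphism for all $T$. Thus $D$ is dualizable. So $\mathrm{Frac}\,\mathcal A$ is closed under cokernels and, by duality, under kernels. The bounds on lengths were noted at the beginning of this section. ∎

**Remark.** Let $\mathcal D$ be a tensor category of moderate growth over $K_0$, and let $K\supset K_0$. The $K$-modules in $\mathrm{Ind}\,\mathcal D$ form a category with simple unit. Proposition 2.2 gives an exact faithful monoidal functor from $\mathcal D$ to a tensor category of moderate growth over $K$.

## 3. Functors to the Verlinde categories

A tensor category is *incompressible* if every tensor functor from it is an equivalence onto a full subcategory closed under subquotients. We use three results over an algebraically closed field $K$ of characteristic $p$.

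(A) Every tensor category of moderate growth has a tensor functor to an incompressible one of moderate growth [4, Theorem A].

(B) Every finite tensor category has a tensor functor to some $\mathrm{Ver}_{p^n}(K)$ [5], [18].

(C) The categories $\mathrm{Ver}_{p^n}(K)$ are finite and incompressible, form an increasing chain, and are compatible with extension of $K$. Every object is a quotient of the image of a tilting $SL_2$-module under a monoidal functor [1]. In particular, every object has finite rank.

In 3.1–3.3 the field $K$ is uncountable and algebraically closed, and $\mathcal V$ is a tensor subcategory of an incompressible category of moderate growth over $K$. A *point* of a commutative algebra $R\in\mathrm{Ind}\,\mathcal V$ is an algebra homomorphism $R\to\mathbf 1$.

**Lemma 3.1.** *Suppose $R$ is generated by a subobject of finite length. If a subobject $N\subset R$ of finite length is not nilpotent, then some point of $R$ is nonzero on $N$.*

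*Proof.* We may assume that $\mathcal V$ is incompressible. By Zorn's lemma we may replace $R$ by a quotient in which $N$ is not nilpotent and every nonzero ideal contains some $N^m$. Products of nonzero ideals are then nonzero. So the free modules $R\otimes Y$, $Y\in\mathcal V$, form a prime category, and Proposition 2.2 applies to $R$-modules.

The resulting field is $\varinjlim_m\mathrm{Hom}_R(RN^m,R)$. It has countable dimension over $K$, so it equals $K$. Thus $F(Y)=Q(R\otimes Y)$ is a tensor functor, and it is fully faithful by incompressibility.

For $Y\subset R$ of finite length, multiplication gives a morphism $F(Y)\to\mathbf 1$, hence a morphism $Y\to\mathbf 1$. These morphisms are compatible with inclusions, products and the unit. They define a point, which is nonzero on $N$. ∎

**Lemma 3.2.** *An invertible object $P\in\mathcal V$ is determined up to isomorphism by the sign $c_{P,P}$. Moreover, $\dim\mathrm{Ext}^1(\mathbf 1,\mathbf 1)\le1$.*

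*Proof.* The sign is multiplicative. If it is $1$, then $P$ is not nilpotent in $\mathrm{Sym}\,P$, and Lemma 3.1 gives $P\cong\mathbf 1$.

Consider an extension $0\to Z\to E\to\mathbf 1\to0$ with $Z=\mathbf 1$. By Lemma 3.1 it splits if $Z^{\otimes m}\to\mathrm{Sym}^mE$ is nonzero for all $m$. Let $F_i\subset E^{\otimes m}$ be the sum of the products with $i$ factors $E$ and $m-i$ factors $Z$. Since $\mathrm{Sym}^mE=H_0(S_m,F_m)$, it suffices that all the maps
$$H_1(S_m,F_i)\to H_1(S_m,F_i/F_{i-1})=H_1(S_i\times S_{m-i},K)\otimes\mathbf 1$$
be surjective. For $p>2$ the target is zero, so every extension splits.

For $p=2$ the target is spanned by classes of transpositions. A transposition in $S_{m-i}$ acts trivially on $E^{\otimes i}\otimes Z^{\otimes(m-i)}$, so its class lifts. The class of a transposition in $S_i$ lifts provided that $H_1(S_2,E\otimes E)\to H_1(S_2,\mathbf 1)$ is surjective. This means that the connecting map
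$$\partial:H_1(S_2,\mathbf 1)=\mathbf 1\to H_0(S_2,E\otimes Z+Z\otimes E)$$
vanishes.

Now take an extension $E$ with $Z=\mathbf 1\oplus\mathbf 1$, formed from two given classes. The target of $\partial$ is an extension of $Z$ by $\mathrm{Sym}^2Z$. The component of $\partial$ in $Z$ vanishes, because $(E\otimes E)/(Z\otimes Z)=E\times_{\mathbf 1}E$ contains the $S_2$-invariant diagonal. So $\partial$ is a binary quadratic form. It vanishes at some $\lambda:Z\to\mathbf 1$, $\lambda\ne0$. By naturality the pushout of $E$ along $\lambda$ has zero connecting map, hence splits. The two classes are therefore linearly dependent. ∎

**Proposition 3.3.** *If $\mathcal V$ is finitely generated, it is finite.*

*Proof.* We use the commutative Hopf algebra $H=\int^YY^*\otimes Y$ of [7, §8]. It is finitely generated, and its points form the commutative group $G$ of monoidal automorphisms of the identity functor. The category of $H$-comodules in $\mathcal V$ is $\mathcal V\boxtimes\mathcal V$, with forgetful functor $\otimes$. If $\mathcal V$ is written as the category of comodules of a coalgebra, then $H$ is the image of the regular bicomodule under $\otimes$. It thus suffices to show that $H$ has finite length.

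Let $J$ be the common kernel of the points. Let $Y\subset H$ be a generating subobject of finite length, and let $Y_0$ be the common kernel of all morphisms $Y\to\mathbf 1$. Then $H/HY_0$ is an ordinary finitely generated $K$-algebra. Hence $J$ is a finitely generated ideal, and it is nilpotent by Lemma 3.1. The quotient $H/J$ is the coordinate ring of the affine algebraic group $G$. If $G$ is finite, we are done.

Otherwise $G$ maps onto $\mathbb G_m$ or $\mathbb G_a$. So $H/J$ contains a transcendental element $f$ which is grouplike or primitive.

For a square-zero ideal $J'$ of a commutative algebra $R$, the connecting map $\mathrm{Hom}(\mathbf 1,R/J')\to\mathrm{Ext}^1(\mathbf 1,J')$ is a derivation. It therefore kills $p$-th powers. Using this for the powers of $J$, we lift some $f^{p^r}$ to an element of $\mathrm{Hom}(\mathbf 1,H)$. The lift is grouplike or primitive modulo the nilpotent ideal $J\otimes H+H\otimes J$. A further $p$-power $g$ of it is exactly grouplike or primitive, and is still transcendental.

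If $g$ is grouplike, its powers define infinitely many nonisomorphic comodule structures on $\mathbf 1$. These are objects $P\boxtimes P^{-1}$ with $P$ invertible. If $g$ is primitive, the elements $g^{p^j}$ give infinitely many independent classes in
$$\mathrm{Ext}^1_{\mathcal V\boxtimes\mathcal V}(\mathbf 1,\mathbf 1)=\mathrm{Ext}^1_{\mathcal V}(\mathbf 1,\mathbf 1)^{\oplus2}.$$
Both cases contradict Lemma 3.2. ∎

**Theorem 3.4.** *Let $\mathcal P$ be an admissible category over $k$.*

(i) *There is a faithful monoidal functor $\mathcal P\to\mathrm{Ver}_{p^n}(K)$ for some $n$ and some uncountable algebraically closed $K\supset k$.*

(ii) *If $k$ is uncountable and algebraically closed, any two faithful monoidal functors $F,F':\mathcal P\to\mathrm{Ver}_{p^n}(k)$ are isomorphic.*

*Proof.* Take $\mathcal R$ from Proposition 1.2. Its objects have moderate growth. Let $\mathcal A$ be the category of linear presheaves on $\mathcal R$, with Day convolution. Proposition 2.2 gives a faithful functor from $\mathcal P$ to $\mathcal D=\mathrm{Frac}\,\mathcal A$.

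(i) Extend the field of $\mathcal D$ to an uncountable algebraically closed field $K$, and apply (A). The image of $\mathcal P$ lies in a finitely generated tensor subcategory, which is finite by Proposition 3.3. Now apply (B).

(ii) Extend $F$ faithfully to $\mathcal R$, and then to a cocontinuous monoidal functor on $\mathcal A$. For a morphism $f$ of $\mathcal R$ take $h$ as in (2). Since $F(\varepsilon)$ is an epimorphism, $F(h)$ maps onto $\mathrm{Ker}F(f)$. So $F$ preserves exactness of sequences of projective presheaves, and it is exact on $\mathcal A$. It kills torsion objects, again because each $F(\varepsilon)$ is an epimorphism.

Thus $F$, and likewise $F'$, extends to an exact monoidal functor on $\mathcal D$. The field of $\mathcal D$ maps $k$-linearly to $k$, so it equals $k$. Restrict both functors to the tensor subcategory generated by $X$. The commutative algebra $\int^MF(M)^*\otimes F'(M)$ is finitely generated and nonzero, and its points are the monoidal isomorphisms between the two functors [7, §8]. Lemma 3.1 with $N=\mathbf 1$ provides a point. ∎

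## 4. Simple algebras and their splitting

In this section algebras are unital and lie in $\mathcal V=\mathrm{Ver}_{p^n}(K)$, with $K$ uncountable and algebraically closed. We need the theorem of Coulembier, Stroiński and Zorman [6]. For an algebra in a finite tensor category it asserts the equivalence of three conditions: there is no nonzero nilpotent ideal; the algebra is a finite product of simple algebras; its modules form an exact module category.

An algebra $A\ne0$ is *Azumaya* if $A\otimes A^{\rm op}\to\mathcal E(A)$ is an isomorphism. Standard algebras and tensor products of Azumaya algebras are Azumaya. For $X\neq0$ the functor $Y\mapsto X\otimes Y$ is an equivalence from $\mathcal V$ to $\mathcal E(X)$-modules. Hence every bimodule over an Azumaya algebra $A$ is $A\otimes Y$ for a unique $Y$, and $A$ is simple with center $\mathbf 1$. See also [8] for Clifford algebras in tensor categories.

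**Lemma 4.1.** *Every simple algebra $A\in\mathcal V$ is Azumaya.*

*Proof.* Let $Z$ be the center. If $0\ne N\subset Z$, then $AN=A$, so $N$ is not nilpotent. By Lemma 3.1 the points of $Z$ have zero common kernel. Thus $Z$ is a product of copies of $\mathbf 1$, and simplicity gives $Z=\mathbf 1$.

Let $E$ be the image of $A\otimes A^{\rm op}$ in $\mathcal E(A)$. Since $A$ is a faithful simple $E$-module, $E$ is indecomposable and has no nonzero nilpotent ideals. So its module category is exact and indecomposable. The internal endomorphism algebra of the module $A$ is $Z=\mathbf 1$. By [9, Theorem 7.10.1], $Y\mapsto A\otimes Y$ is an equivalence from $\mathcal V$ to $E$-modules.

Write $E\cong A\otimes Y$. Then $A\cong\underline{\mathrm{Hom}}_E(E,A)\cong Y^*$. Hence $A\otimes A$, $E$ and $\mathcal E(A)$ have the same Frobenius–Perron dimension. The epimorphism $A\otimes A^{\rm op}\to E$ and the inclusion $E\subset\mathcal E(A)$ are therefore isomorphisms. ∎

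Let $A$ be Azumaya, and let $s$ be the automorphism $c_{A,A}$ of $B=A\otimes A$. The bimodule obtained by twisting $B$ with $s$ is $B\otimes P(A)$. The object $P(A)$ has Frobenius–Perron dimension 1, so it is invertible. By Lemma 3.2 it is $\mathbf 1$ or, for $p>2$, $\Pi$. It is $\mathbf 1$ exactly when $s$ is conjugation by an invertible $t\in\mathrm{Hom}(\mathbf 1,B)$, the analogue of the classical Goldman element.

The invariant $P$ is multiplicative, and $P(\mathcal E(X))=\mathbf 1$. Also $P(C)=\Pi$, since $s$ acts nontrivially on the even part of $C\otimes C$, which is commutative.

**Proposition 4.2.** *For every simple algebra $A\in\mathcal V$ there is a standard algebra $A_1$ in some $\mathrm{Ver}_{p^{n'}}(K')$, $K'\supset K$, with $\mathrm{Id}_K(A_1)=\mathrm{Id}_K(A)$.*

*Proof.* Put $D=A$ if $P(A)=\mathbf 1$, and $D=A\otimes C$ otherwise. Then $P(D)=\mathbf 1$. Choose $t$ for $D$ as above. Its square is central, so we may assume $t^2=1$.

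Let $t_i$ be $t$ placed in the factors $i,i+1$ of $D^{\otimes m}$. Both $t_it_{i+1}t_i$ and $t_{i+1}t_it_{i+1}$ equal $t$ placed in the factors $i,i+2$. We obtain a homomorphism $\sigma\mapsto t_\sigma$ from $S_m$ to the units of $\mathrm{Hom}(\mathbf 1,D^{\otimes m})$. Conjugation by $t_\sigma$ is the permutation $\sigma$ of the factors.

Let $T^+=\sum t_\sigma$ and $T^-=\sum\mathrm{sgn}(\sigma)t_\sigma$. The composite of $b\mapsto T^+b$ with $y_m$ is $b\mapsto T^+bT^-$. By (C) it vanishes for large $m$. As $D^{\otimes m}$ is simple, $T^+=0$ or $T^-=0$. Replacing $t$ by $-t$ if necessary, we may assume $T^-=0$.

Define a category $\mathcal P$ as follows. Its objects are pairs $(Y,m)$, where $m\geq0$ and $Y$ is a direct sum of tensor products of $A$, $A^*$ and, for $p>2$, $\Pi$. Put
$$\mathrm{Hom}((Y,m),(Y',m))=\mathrm{Hom}_{\mathcal V}(Y,Y'\otimes D^{\otimes m}),$$
with no nonzero morphisms between pairs with different $m$. Composition uses the multiplication of $D^{\otimes m}$. Put $(Y,m)\otimes(Y',m')=(Y\otimes Y',m+m')$, and tensor morphisms in $\mathcal V$. The symmetry is $c_{Y,Y'}\otimes t_\rho$, where $\rho$ exchanges the two blocks. It is natural because conjugation by $t_\rho$ permutes the factors. The other axioms follow because $\sigma\mapsto t_\sigma$ is a homomorphism.

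This category is prime since $\mathcal V$ is prime. The object $X=(\mathbf 1,1)$ has finite rank since $T^-=0$. So $\mathcal P$ is admissible over $K$. The identity of $D$, viewed as a morphism $(D,1)\to(\mathbf 1,1)$, makes $X$ a $D$-module, and $c_{X,X}$ is the action of $t$.

Take a faithful functor $F$ from Theorem 3.4(i), and put $X'=F(X)\ne0$. The algebra $F(D)$ is Azumaya, hence simple, so it embeds in $\mathcal E(X')$. The symmetry of $X'\otimes X'$ is a morphism $\mathbf 1\to\mathcal E(X')\otimes\mathcal E(X')$ which factors through $F(D)\otimes F(D)$. But this morphism is the coevaluation for the trace pairing on $\mathcal E(X')$. Hence $F(D)=\mathcal E(X')$.

If $D=A$, then $F(A)$ is standard. Otherwise $F(\Pi)\cong\Pi$ by Lemma 3.2, so $F(C)\cong C$, and $F(A)$ is the centralizer of $C$ in $\mathcal E(X')$. Every $C$-module in $\mathrm{Ver}^+\boxtimes\mathrm{sVec}$ is $C\otimes X''$ with $X''\in\mathrm{Ver}^+$. Thus $F(A)\cong\mathcal E(X'')\otimes C^{\rm op}$, and $C^{\rm op}\cong C$. In both cases $A_1=F(A)$ has the same identities as $A$, because $F$ is faithful. ∎

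## 5. Verbally prime ideals come from standard algebras

A *multilinear ideal* $I$ is a family of subspaces $I_m$ of multilinear polynomials in $x_1,\dots,x_m$, stable under permutation of variables, multiplication by a new variable on either side, and the substitutions $x_i\mapsto x_ix_{m+1}$. These are exactly the multilinear parts of T-ideals. Indeed, the T-ideal generated by $I$ is multigraded and has multilinear part $I$.

Call $I$ *prime* if $x_1\notin I$ and the following holds. For $f,g\notin I$ written in disjoint variables, and a new variable $z$, at least one of $fg$, $fzg$ is not in $I$.

**Lemma 5.1.** *The multilinear parts of verbally prime T-ideals are exactly the prime multilinear ideals.*

*Proof.* A T-ideal containing $fg$ and $fzg$ contains the product of the T-ideals generated by $f$ and $g$. This gives one direction.

For a prime $I$, choose a T-ideal $\Gamma$ maximal among those with multilinear part $I$. Any two strictly larger T-ideals contain multilinear polynomials $f,g\notin I$. Their product contains $fg$ and $fzg$, so it does not lie in $\Gamma$. ∎

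Let $\mathcal P_0$ be the free monoidal category on an associative algebra $X$ without unit. A basis of $\mathrm{Hom}(X^{\otimes m},X^{\otimes l})$ consists of the $l$-tuples of nonempty words in which each of $x_1,\dots,x_m$ occurs once. For a multilinear ideal $I$, let $\mathcal N$ consist of the morphisms $\varphi$ such that $\psi(\varphi\otimes1_{X^{\otimes r}})\in I$ for all $r$ and all $\psi$ with target $X$. This is the largest tensor ideal whose morphisms with target $X$ form $I$. Put $\mathcal P_I=\mathcal P_0/\mathcal N$.

**Lemma 5.2.** *If $I$ is nonzero and prime, then $\mathcal P_I$ is admissible.*

*Proof.* Let $\varphi,\varphi'\notin\mathcal N$. Choose $f=\psi(\varphi\otimes1)$ and $g=\psi'(\varphi'\otimes1)$ outside $I$. Up to a permutation of variables, both $fg$ and $fzg$ have the form $\psi''(\varphi\otimes\varphi'\otimes1)$. So $\varphi\otimes\varphi'\notin\mathcal N$, and $\mathcal P_I$ is prime.

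By Kemer's theorem [13], a PI-algebra in characteristic $p$ satisfies all multilinear identities of some matrix algebra $M_r(k)$. Thus $I$ contains every multilinear polynomial alternating in $r^2+1$ variables. This means that $y_{r^2+1}\in\mathcal N$. ∎

**Theorem 5.3.** *Let $k$ be a field of characteristic $p>0$. The multilinear parts of the nonzero verbally prime T-ideals over $k$ are exactly the sets $\mathrm{Id}_k(A)$, where $A$ is a standard algebra in $\mathrm{Ver}_{p^n}(K)$ for some $n$ and some algebraically closed field $K\supset k$.*

*Proof.* Let $A$ be simple, and let $f,g\notin\mathrm{Id}_k(A)$. The images of $f$ and of $g$ each generate $A$ as an ideal. Hence $fzg\notin\mathrm{Id}_k(A)$. So $\mathrm{Id}_k(A)$ is prime, and it is nonzero since $A$ has finite rank. Lemma 5.1 gives one inclusion.

Conversely, the multilinear part $I$ of a nonzero verbally prime T-ideal is prime, and it is nonzero by linearization. By Lemma 5.2 and Theorem 3.4(i) there is an algebra $B$, possibly without unit, in some $\mathrm{Ver}_{p^n}(K)$, with $K$ uncountable and $\mathrm{Id}_k(B)=I$. Let $J$ be its largest nilpotent ideal. Applying [6] after adjoining a unit, we get
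$$B/J=A_1\times\dots\times A_r$$
with simple unital algebras $A_i$. Clearly $I\subset\mathrm{Id}_k(A_i)$ for all $i$.

Suppose all these inclusions are strict, and choose $f_i\in\mathrm{Id}_k(A_i)\setminus I$. By primeness, some product $g$ of the $f_i$ in disjoint variables, possibly with new variables between the factors, is not in $I$. If $r=0$, take $g=x_1$. The image of $g$ on $B$ lies in $J$. Primeness also gives products of arbitrarily many copies of $g$ outside $I$. This contradicts the nilpotence of $J$.

Hence $I=\mathrm{Id}_k(A_i)$ for some $i$, and Proposition 4.2 completes the proof. ∎

**Theorem 5.4.** *If $k$ is algebraically closed, two standard algebras in $\mathrm{Ver}_{p^n}(k)$ with the same multilinear identities are isomorphic. The identities determine the series, and they determine $X$, up to a factor $\Pi$ in the first series when $p>2$.*

*Proof.* Equality of identities survives extension of $k$. Isomorphisms between two given algebras or objects form a variety over $k$, so their existence descends. We may therefore assume $k$ uncountable.

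Let $A$ be Azumaya and $I=\mathrm{Id}_k(A)$. We claim that the functor $F:\mathcal P_0\to\mathrm{Ver}_{p^n}(k)$ with $F(X)=A$ has kernel $\mathcal N$. The kernel lies in $\mathcal N$ by maximality. Conversely, let $\varphi\in\mathcal N$, and let $U\subset A^{\otimes l}$ be the image of $F(\varphi)$. The operation
$$(u_1a_1v_1)(u_2a_2v_2)\cdots(u_la_lv_l)$$
vanishes when $a_1\otimes\dots\otimes a_l$ is restricted to $U$. Since $A\otimes A^{\rm op}=\mathcal E(A)$, the composite $\mathcal E(A)^{\otimes l}\otimes U\to A^{\otimes l}\to A$ is zero. Restrict it to the subobject $A^*\subset\mathcal E(A)$ of operators with values in $\mathbf 1\subset A$. The evaluation $(A^*)^{\otimes l}\otimes U\to\mathbf 1$ is then zero, so $U=0$.

Two standard algebras with identities $I$ thus define two faithful functors on $\mathcal P_I$. By Theorem 3.4(ii) the functors are isomorphic, and so are the algebras.

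The invariant $P(A)$ distinguishes the two series. If $\mathcal E(X)\cong\mathcal E(X')$, then $X'$ is an $\mathcal E(X)$-module, so $X'\cong X\otimes Y$. Here $Y$ has Frobenius–Perron dimension 1, hence is $\mathbf 1$ or $\Pi$.

For the second series, tensor an isomorphism with $C^{\rm op}$ and use $C\otimes C^{\rm op}\cong\mathcal E(\mathbf 1\oplus\Pi)$. The first case gives $X\oplus(\Pi\otimes X)\cong X'\oplus(\Pi\otimes X')$. Taking components in $\mathrm{Ver}^+_{p^n}$ yields $X\cong X'$. ∎

**Corollary 5.5.** *Let $k$ be algebraically closed of characteristic $p>0$. If two PI-algebras $R,R'$ over $k$ have verbally prime T-ideals, then the multilinear identities of $R\otimes R'$ form the multilinear part of a verbally prime T-ideal.*

*Proof.* Let $P_m$ be the space of multilinear polynomials of degree $m$, and let $I,I'$ be the multilinear identities of $R,R'$. The identities of $R\otimes R'$ form the kernel of the map
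$$P_m\to P_m/I_m\otimes_kP_m/I'_m$$
which sends a word $w$ to $w\otimes w$.

Choose standard algebras $A,A'$ over fields $K,K'$ as in Theorem 5.3. The ring $K\otimes_kK'$ is a domain, so it embeds in an algebraically closed field $K''$. Extend both algebras to $K''$. By linear disjointness of $K$ and $K'$, the target of the displayed map embeds in $\mathrm{Hom}((A\otimes A')^{\otimes m},A\otimes A')$. Its kernel is therefore the degree $m$ part of $\mathrm{Id}_k(A\otimes A')$. The algebra $A\otimes A'$ is Azumaya, hence simple, so its identities form a prime multilinear ideal. Apply Lemma 5.1. ∎

## References

1. D. Benson, P. Etingof and V. Ostrik, *New incompressible symmetric tensor categories in positive characteristic*, Duke Math. J. **172** (2023) 105–200.
2. K. Coulembier, *Monoidal abelian envelopes*, Compos. Math. **157** (2021) 1584–1609.
3. K. Coulembier, *Maximal ideals in the finitary symmetric group algebra in characteristic two*, arXiv:2608.18782.
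4. K. Coulembier, P. Etingof and V. Ostrik, *Incompressible tensor categories*, Adv. Math. **457** (2024); arXiv:2306.09745.
5. K. Coulembier and J. Flake, *The Benson–Etingof–Ostrik conjecture for finite tensor categories*, arXiv:2610.04096.
6. K. Coulembier, M. Stroiński and T. Zorman, *Simple algebras and exact module categories*, arXiv:2501.06629.
7. P. Deligne, *Catégories tannakiennes*, in "The Grothendieck Festschrift, Volume II", Birkhäuser, 1990, pp. 111–195.
8. P. Etingof, *Clifford and Weyl algebras in symmetric tensor categories*, arXiv:2607.16910.
9. P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, *Tensor Categories*, Amer. Math. Soc., 2015.
10. P. Etingof and D. Penneys, *Rigidity of non-negligible objects of moderate growth in braided categories*, arXiv:2412.17681.
11. D.I. Gurevich, *Algebraic aspects of the quantum Yang–Baxter equation*, Leningrad Math. J. **2** (1991) 801–828.
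12. A.R. Kemer, *Ideals of Identities of Associative Algebras*, Amer. Math. Soc., 1991.
13. A.R. Kemer, *Multilinear identities of the algebras over a field of characteristic $p$*, Internat. J. Algebra Comput. **5** (1995) 189–197.
14. A.R. Kemer, *Remarks on the prime varieties*, Israel J. Math. **96** (1996) 341–356.
15. A.R. Kemer, *Multilinear components of the prime subvarieties of the variety $\mathrm{Var}(M_2(F))$*, Algebr. Represent. Theory **4** (2001) 87–104.
16. V.N. Latyshev, *On Regev's theorem on identities in a tensor product of PI-algebras* (in Russian), Uspekhi Mat. Nauk **27** (4) (1972) 213–214.
17. R. McRae, *Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras*, arXiv:2611.17732.
18. OpenAI, *Fiber functors for finite symmetric tensor categories in positive characteristic*, preprint, 2026, github.com/openai/math.
19. Yu.P. Razmyslov, *Identities of Algebras and Their Representations*, Amer. Math. Soc., 1994.
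20. L.M. Samoilov, *On multilinear components of prime subvarieties in the variety $\mathrm{Var}(M_{1,1})$*, Math. Notes **87** (2010).
21. S. Skryabin, *Hecke symmetries: an overview of Frobenius properties*, arXiv preprint, 2021.
22. *Strongly semisimple Lie algebras in $\mathrm{Ver}_p$*, arXiv:2612.20159.
23. V. Voevodsky, *$\mathbb A^1$-homotopy theory*, Doc. Math., Extra Vol. ICM I (1998) 579–604.
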